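\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hT}{\widehat{\mathfrak{t}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
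\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\IW}{\mathcal{IW}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\Leg}{\mathsf{Leg}}
\newcommand{\Hck}{\mathcal{H}\mathrm{ck}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\ULA}{\mathrm{ULA}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Whit}{\mathrm{Whit}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
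\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator*{\colim}{colim}

\title{\Large Derived geometric Satake equivalence with several legs\\ on the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bando proved a derived version of the geometric Satake equivalence of Fargues--Scholze for one leg and $\Qlb$-coefficients.
We treat an arbitrary finite set $I$ of legs.
The universally locally acyclic complexes on the local Hecke stack over $(\Div^1)^I$ are identified, monoidally and naturally in $I$, with coherent complexes on a spectral Hecke stack built from the dual group.
If the group is quasi-split or has connected center, this holds with integral and torsion coefficients for every $\ell\neq p$.
We show that the statement modulo $\ell$ fails for an inner form of $\mathrm{SL}_\ell$.
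\end{abstract}

\section{Introduction}
Let $F$ be a finite extension of $\QQ_p$, let $G$ be a connected reductive group over $F$, and let $\ell\neq p$ be a prime.
The geometric Satake equivalence recovers the representations of the dual group $\hG$ from perverse sheaves on the local Hecke stack; see \cite{MV} in equal and \cite{Zhu} in mixed characteristic.
With coefficients of characteristic zero, Bezrukavnikov--Finkelberg \cite{BF} described the whole derived category, and Bando \cite{Ban1} transported their description to mixed characteristic.
Partial results for integral and modular coefficients are in \cite{ZhuZ,Ric}.
For $D$-modules on an algebraic curve, Campbell--Raskin \cite{CR} allow any number of legs, which may move and collide.

On the Fargues--Fontaine curve the legs are parametrized by $X=\Div^1$.
For every finite set $I$, Fargues--Scholze \cite[Chapter VI]{FS} construct an equivalence
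\begin{equation}\label{eqn:FS}
\mathrm{Sat}(\Hck_{G,X^I},\Lambda)\simeq \Rep((\hG\rtimes W_F)^I,\Lambda).
\end{equation}
Its naturality in $I$ is what produces $L$-parameters and the spectral action.
The derived category was computed by Bando \cite[Theorem 1.1]{Ban2} when $|I|=1$ and $\Lambda=\Qlb$:
\begin{equation}\label{eqn:Bando}
\cD^{\ULA}(\Hck_{G,X},\Qlb)\simeq \Sym(\hg(-1)[-2])\text{-mod}^{\mathrm{perf}}(\cD\Rep(\hG\rtimes W_F,\Qlb)).
\end{equation}

We treat all $I$, and also integral coefficients.
One cannot simply replace $\hG\rtimes W_F$ and $\hg$ in (\ref{eqn:Bando}) by their $I$-th powers.
For $G=\Gm$ and two legs, the sheaves attached to the characters $(0,0)$ and $(1,-1)$ live on two copies of $X^2$ that meet along the diagonal.
After a Tate twist there is a nonzero $\Ext^2$ between them, whereas the corresponding modules are orthogonal.

Instead we imitate the definition of the Hecke stack.
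Let $\Gamma\subset X^I\times X$ be the union of the graphs of the legs, with projection $\gamma\colon\Gamma\to X^I$.
For a sheaf $R$ of animated $\Lambda$-algebras on the base, let $R^+$ and $R^\circ$ be the rings of \'etale cochains, with coefficients in $R$, of $\Gamma$ and of its punctured neighborhood.
Put
\[
L^+\hG(R)=\hG(R^+),\qquad L\hG(R)=\hG(R^\circ),\qquad \Hck^{\spec}_{\hG,X^I}=L^+\hG\backslash L\hG/L^+\hG .
\]
We will see that $L\hG/L^+\hG=\Spec\sO$ for a sheaf of algebras $\sO$ on $X^I$ with
\[
H^{-d}(\sO)=\textstyle\bigwedge^d\bigl(\gamma_*\hg^*(1)\bigr).
\]
Thus a quasi-coherent complex on $\Hck^\spec_{\hG,X^I}$ is an \'etale $\sO$-module that is equivariant for $\gamma_*\hG$.
The stalks of this sheaf of groups have one factor $\hG$ for each distinct leg.
Let $\Coh^{\ULA}$ consist of the modules that have bounded weights and whose underlying complex is locally constant with perfect fibers.
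Precise definitions are in \S\ref{sec:spec}.

\begin{thm}\label{thm:main}
Let $L$ be a finite extension of $\QQ_\ell(\mu_{p^3})$ with uniformizer $\varpi$, and let $\Lambda$ be $\cO_L/\varpi^n$, $\cO_L$, $L$ or $\Qlb$.
Assume one of the following.
\begin{itemize}
\item[(a)] $G$ is quasi-split or has connected center.
\item[(b)] The order of the center of $G_{\mathrm{der}}$ is invertible in $\Lambda$. This is automatic for $L$ and $\Qlb$.
\end{itemize}
Then for every finite set $I$ there is an equivalence of stable monoidal $\infty$-categories
\[
\Theta_I\colon\cD^{\ULA}(\Hck_{G,X^I},\Lambda)\simeq\Coh^{\ULA}(\Hck^{\spec}_{\hG,X^I},\Lambda),
\]
linear over the locally constant complexes on $X^I$.
These equivalences are natural for all maps of finite sets, and hence compatible with fusion products.
They extend (\ref{eqn:FS}), a representation being placed on the unit section.
\end{thm}

For one leg and $\Qlb$-coefficients this is the Koszul dual form of (\ref{eqn:Bando}); see Remark \ref{rmk:oneleg}.
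The hypothesis cannot simply be dropped.
We show in Proposition \ref{prop:counter} that the conclusion fails modulo $\ell$ for an inner form of $\mathrm{SL}_\ell$, already with one leg.
So the derived category, unlike (\ref{eqn:FS}), can distinguish inner forms.

The proof goes through a statement over an arbitrary base and without local acyclicity.

\begin{thm}\label{thm:family}
Let $G$ be quasi-split and $\Lambda=\cO_L/\varpi^n$.
For every small v-stack $S\to X^I$ there is an equivalence
\[
\cD^b(\Hck_{G,S},\Lambda)\simeq\QCoh^b(\Hck^\spec_{\hG,S},\Lambda),
\]
natural in $S$ and $I$.
Here the left side consists of the bounded complexes with quasi-compact support and the right side of the bounded complexes with bounded weights, these conditions being v-local on $S$.
The relative perverse t-structure corresponds to the standard one.
\end{thm}

Our starting point is the idea of Gaitsgory and Lurie that is carried out for $D$-modules in \cite{CR}.
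The Hecke category acts on a Whittaker category, which is a category of representations of $\hG$, and this action commutes with Hecke operators at other points of the curve.
In the topological setting, the endofunctors with this property are the sheaves on the spectral Hecke stack; see \cite{BFN} and \cite[\S12]{AG}.
Proposition \ref{prop:commutant} is the substitute for this fact on $\Div^1$, and it yields the functor $\Theta$.

That $\Theta$ is an equivalence can be checked over $\Spd C$.
There we compare the two orders of convolution with a moving leg, and deduce that $H^{-1}(\sO)$ acts faithfully.
A bound on the amplitude of a single algebra then finishes the proof, by an argument in the style of Milnor--Moore \cite{MM}.
This works for all $\ell\neq p$ and does not use \cite{BF,Ban1,Ban2}.

We also need the geometric Casselman--Shalika formula over $\Spd C$.
In equal characteristic it is proved in \cite{FGV,NP}, and in \cite{BGMRR} for modular coefficients; see \cite{ILZ,ALWY} for the Witt vector setting.
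We include a proof, modeled on \cite{BGMRR} and \cite{AB}, that is valid for diamonds.
We do not construct an $\mathbb E_3$-structure, and we assert no coherence beyond monoidality, linearity and naturality in $S$ and $I$.

\subsubsection*{Plan of paper}
Notation is fixed in \S\ref{sec:prelim}.
In \S\ref{sec:spec} we study the spectral Hecke stack.
In \S\ref{sec:whit} we compute Whittaker coefficients over $\Spd C$, and in \S\ref{sec:functor} we construct $\Theta$.
It is shown to be an equivalence over $\Spd C$ in \S\ref{sec:point} and in general in \S\ref{sec:global}.

\section{Notation and Preliminaries}\label{sec:prelim}
\subsection{Fundamental notation}\label{ssc:fund}
Let $C$ be a completed algebraic closure of $F$.
All v-stacks are over the residue field of $C$.
Categories are $\infty$-categories and functors are derived.
In a stable category, $\Hom$ is the mapping complex.
We suppress cutoff cardinals.

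Until \S\ref{ssc:general} the ring $\Lambda$ is torsion.
It is $\cO_L/\varpi^n$, or the base change of this ring along $\ZZ[\mu_{p^3}]\to\ZZ[\mu_{p^\infty}]$, or one of the finitely many local factors of the base change.
For the other rings in Theorem \ref{thm:main}, both sides are defined by the recipe of \cite[\S2.5]{Ban2}.
Namely, one chooses a finite Galois extension $E/F$ over which $G$ is unramified and works over $(\Spd\breve E)^I$.
There one takes the limit over $n$, inverts $\ell$, and takes the colimit over $L$, stopping at the desired ring.
Finally one takes $(W_F/I_E)^I$-invariants.

We write $\cD(S)=\cD_{\text{\'et}}(S,\Lambda)$ as in \cite{Sch}.
If $f$ is cohomologically smooth, $f^*$ has a left adjoint $f_\natural$ satisfying base change and the projection formula.
A \emph{test space} is a strictly totally disconnected perfectoid space.
Its \'etale covers split.
By a \emph{closed subspace} of a test space $S$ we mean the preimage of a closed subset of $\pi_0S$, which is again a test space.
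By v-descent, $\cD(Y)$ is the limit of $\cD(S)$ over the test spaces $S\to Y$.
We define all our categories over test spaces and extend them by this limit.

\subsection{Legs and the dual group}
The map $X\to *$ is proper and cohomologically smooth, with dualizing complex $\Lambda(1)[2]$; see \cite[II.1.21]{FS} and \cite[24.5]{Sch}.

Let $\Leg$ be the category of pairs $(S,Z)$, with $S$ a test space and $Z\subset X(S)$ finite.
A morphism $(S,Z)\to(S',Z')$ is a map $S'\to S$ with $Z|_{S'}\subset Z'$.
A \emph{diagram} is a functor on $\Leg$.
A map $S\to X^I$ gives such a pair, so naturality on $\Leg$ includes naturality in $I$.
Naturality in $\Lambda$ is obtained by taking $\Lambda$ as a third index, which changes none of the arguments.

Let $\Gamma_Z\subset S\times X$ be the union of the graphs of the elements of $Z$, and $j\colon U_Z\to S\times X$ its complement.
Let $\pr\colon S\times X\to S$ and $\gamma\colon\Gamma_Z\to S$ be the projections, and $Z(s)$ the fiber of $\gamma$ at a geometric point $s$.
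For a local system $E$ on $X$ and $A\in\cD(S)$, duality gives
\begin{equation}\label{eqn:purity}
R\Gamma_{\Gamma_Z}(S\times X,E^\vee\otimes\pr^*A)=\Hom(\gamma_*E(1)[2],A).
\end{equation}

\begin{lemm}\label{lemm:Gamma}
The space $\Gamma_Z$ is a cofiltered limit of quotients $\Gamma_a$ of $Z\times S$ that are finite \'etale over $S$.
In particular it is a test space.
The sheaf $\gamma_*\Lambda$ is projective.
\end{lemm}
\begin{proof}
The space $\Gamma_Z$ is obtained from $Z\times S$ by identifying $y$ and $y'$ over the closed subspace $\{y=y'\}$.
Making the identifications over open and closed neighborhoods of these subspaces gives the $\Gamma_a$.

Write $Z=\{y_1,\dots,y_m\}$.
Then $\gamma_*\Lambda$ is filtered by the extensions by zero of $\Lambda$ from the open sets $\{y_i\neq y_1,\dots,y_{i-1}\}$.
Each locus $\{y=y'\}$ is the zero set of a function on an untilt.
So these open sets are countable disjoint unions of open and closed subsets, and the graded pieces are projective.
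\end{proof}

We use the dual group $\hG$ over $\Lambda$ with the $W_F$-action of \cite[VI.11.1]{FS}, which includes a cyclotomic twist.
The action factors through a finite quotient.
Thus $\hG$ is a locally constant sheaf of split reductive groups on $X$, and it is constant on $\Gamma_Z$.
Put $\hG^Z=\prod_{y\in Z}y^*\hG$.
We write $V_\lambda$ for the Weyl module of highest weight $\lambda$, and $V(\nu)$ for a weight space of $V$.

\subsection{Preliminaries on geometric Satake}
Let $L_Z^+G\subset L_ZG$, $\Gr_Z$ and $\Hck_Z$ be the loop groups, the Grassmannian and the local Hecke stack of the divisor $\sum_{y\in Z}y$ \cite[\S VI.1]{FS}.
Sheaves on $\Gr_Z$ and $\Hck_Z$ are always assumed to have quasi-compact support, and $\delta$ is the constant sheaf on the unit section.
Convolution $\star$ makes $\cD(\Hck_Z)$ a diagram of monoidal categories, acting from the right on the diagram $\cD(\Gr_Z)$.
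On underlying sheaves, the transition functor for $Z\subset Z^+$ is pushforward along $\Gr_Z\subset\Gr_{Z^+}$.

If $Z$ and $Z'$ have disjoint graphs, then $\Hck_{Z\sqcup Z'}=\Hck_Z\times_S\Hck_{Z'}$ as groupoids, so the exterior product is monoidal.
We always modify its monoidal structure by the parity sign of \cite[\S VI.9]{FS}.
We use the following results.
\begin{itemize}
\item[(S1)] \cite[\S\S VI.9--VI.11, IX.2]{FS}
The inverse $V\mapsto\cS_V$ of (\ref{eqn:FS}) is exact, monoidal, linear over $\Rep(W_F^I)$ and natural in $I$.
It respects exterior products where the legs are disjoint.
It is compatible with constant terms for Levi subgroups, and with homomorphisms that are isomorphisms on adjoint groups.
\item[(S2)] \cite[VI.4.2, VI.6.4, VI.6.5, VI.7.4]{FS}
Let $\CT\colon\cD(\Hck_Z)\to\cD(S)$ be the shifted constant term for a Borel subgroup, followed by pushforward to $S$.
It is $\cD(S)$-linear, conservative and t-exact for the relative perverse t-structure.
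It commutes with base change, and $\CT(\cS_V)=V$ with its weight grading.
A complex $\cF$ is ULA if and only if $\CT(\cF)$ is locally constant with perfect fibers.
Over $\Spd C$, it is ULA if and only if its stalks are perfect.
\end{itemize}

\section{Spectral Hecke stack}\label{sec:spec}
\subsection{Definition and monoidal structure}\label{ssc:def}
A \emph{prestack} over $S$ is a functor to anima on pairs $(S',R)$, where $S'\to S$ is a test space and $R$ is a hypercomplete sheaf of animated $\Lambda$-algebras on $S'$.
Its category $\QCoh$ is the limit, over its points, of the categories of $R$-modules in $\cD(S')$.
A map is \emph{affine} if its fiber over each $(S',R)$ is represented by a sheaf of $R$-algebras.

For $Z\subset Z^+$ define animated rings and group prestacks by
\begin{gather*}
R^+=\Gamma(\Gamma_{Z^+},\pr^*R),\qquad R^\circ=\Gamma(\Gamma_{Z^+},j_*j^*\pr^*R),\\
L^+_{Z^+}\hG(R)=\hG(R^+),\qquad L_{Z,Z^+}\hG(R)=\hG(R^\circ).
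\end{gather*}
Here $j$ is the inclusion of $U_Z$, everything is pulled back to $S'$, and $j_*$ is taken in sheaves of animated rings.
Put $L_Z\hG=L_{Z,Z}\hG$ and
\[
\Hck^\spec_Z=BL_Z^+\hG\times_{BL_Z\hG}BL_Z^+\hG .
\]
Let $h_1,h_2$ be the two projections and $e$ the diagonal.

\begin{prop}\label{prop:affine}
The quotient $\Gr^\spec_Z=L_{Z,Z^+}\hG/L^+_{Z^+}\hG$ does not depend on $Z^+$.
It classifies the $\hG(\pr^*R)$-torsors on $S'\times X$ that are trivialized over $U_Z$.
It is represented by a sheaf $\sO$ of animated algebras on $S$ with $H^{-d}(\sO)=\bigwedge^dP$, where $P=\gamma_*\hg^*(1)$.
\end{prop}
\begin{proof}
Put $\mathcal G=\hG(\pr^*R)$.
Torsors trivialized over $U_Z$ are sections of $j_*j^*\mathcal G/\mathcal G$.
This sheaf is trivial on $U_Z$, so its sections can be computed on $\Gamma_{Z^+}$.
On a test space, sections commute with the quotient.
This proves the first two claims.

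By (\ref{eqn:purity}), the complex underlying $R^\circ$ is the connective cover of an extension of $\Hom(\gamma_*\Lambda(1)[1],R)$ by $R^+$.
The functors $(-)^+$ and $\Hom(\gamma_*\Lambda,-)$ are t-exact by Lemma \ref{lemm:Gamma}.
It follows that $\Gr^\spec_Z(R)=\lim_m\Gr^\spec_Z(\tau_{\le m}R)$.
It also follows, for $R_0$ discrete and $M$ a connected $R_0$-module, that
\begin{equation}\label{eqn:tangent}
\Gr^\spec_Z(R_0)=*,\qquad\Gr^\spec_Z(R_0\oplus M)=\Map(P[1],M).
\end{equation}
Let $R_0=\pi_0R$ and $m\ge1$.
The map $\tau_{\le m}R\to\tau_{\le m-1}R$ is a pullback of $R_0\to R_0\oplus\pi_mR[m+1]$.
Both loop groups preserve this pullback square.
Since $\hG$ is smooth, both send the latter map to a bijection on $\pi_0$.
So their quotient preserves the square too, and we get a fiber sequence
\[
\Gr^\spec_Z(\tau_{\le m}R)\to\Gr^\spec_Z(\tau_{\le m-1}R)\to\Map(P,\pi_mR[m]).
\]
Its base is connected, because $P$ is projective.

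Let $\sO$ be the free animated algebra on $P[1]$, so that $\pi_d\sO=\bigwedge^dP$.
By (\ref{eqn:tangent}) the identity of $P$ is a point over $\tau_{\le1}\sO$, and by the above it lifts to $\sO$.
The resulting map $\Spec\sO\to\Gr^\spec_Z$ is an equivalence on the rings $R_0\oplus M$.
By induction on the Postnikov tower it is an equivalence on all rings.
\end{proof}

Thus $BL_Z^+\hG\to BL_Z\hG$ is affine, and $h_{2*}$ identifies $\QCoh(\Hck^\spec_Z)$ with the $L_Z^+\hG$-equivariant $\sO$-modules.
We write $\omega$ for the underlying object of $\cD(S)$.

Affineness also identifies $\QCoh(\Hck_Z^\spec)$ with the continuous $\QCoh(BL_Z\hG)$-linear endofunctors of $\QCoh(BL_Z^+\hG)$, since both are bimodules over the same algebra.
This defines the monoidal structure.
We let endofunctors act from the right, by $M\star\mathcal M=h_{2*}(h_1^*M\otimes\mathcal M)$.

By Proposition \ref{prop:affine}, $BL^+_{Z^+}\hG\to BL_{Z,Z^+}\hG$ is a base change of $BL^+_Z\hG\to BL_Z\hG$.
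So we have the following equivalent description.
\begin{itemize}
\item[($*$)] $\QCoh(\Hck_Z^\spec)$ is the category of continuous endomorphisms of the diagram $\QCoh(BL^+_{Z^+}\hG)$, indexed by the objects $(S',Z^+)$ under $(S,Z)$, that are linear over the diagram $\QCoh(BL_{Z,Z^+}\hG)$.
\end{itemize}
Restriction of indices and of scalars now makes $\QCoh(\Hck_Z^\spec)$ a diagram of monoidal categories.
On kernels, the transition functor for $Z\subset Z^+$ is pull-push through $L^+_{Z^+}\hG\backslash L_{Z,Z^+}\hG/L^+_{Z^+}\hG$, as it is for $G$.

\begin{defi}
An object $\mathcal M\in\QCoh(\Hck^\spec_Z)$ lies in $\QCoh^b$ if $\omega(\mathcal M)$ is bounded and the weights of $\hG^{Z(s)}$ on the cohomology of its stalks lie in a finite set independent of $s$.
It lies in $\Coh^\ULA$ if moreover $\omega(\mathcal M)$ is locally constant with perfect fibers.
\end{defi}

\subsection{Categories of representations}
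By Lemma \ref{lemm:Gamma}, $L_Z^+\hG$ is the filtered union of the subgroups $\hG^{\Gamma_a}\subset\hG^Z$.
Locally on $S$, each of them is a power of $\hG$.
Thus $\QCoh(BL_Z^+\hG)=\lim_a\QCoh(B\hG^{\Gamma_a})$.
Let
\[
\cK_Z(S)\subset\QCoh(B\hG^Z),\qquad\cR_Z(S)\subset\QCoh(BL_Z^+\hG)
\]
be the thick subcategories generated by the objects $V\otimes A$, with $A\in\cD(S)$ and $V$ a finite projective representation of $\hG^Z$.
Weyl modules suffice as generators.
We regard these as small categories, and consider exact functors with no continuity condition.

Let $H$ be split reductive over $\ZZ$ and $V$ a lattice representation.
The cobar complex of $V^\vee$ has finitely generated total cohomology \cite[II.4, II.B]{Jan}.
So it is homotopy equivalent to a finite complex of lattices, whose dual we denote by $V_H$.
Hence
\begin{equation}\label{eqn:coinv}
\Hom_{BH}(V\otimes B,A)=\Hom(V_H\otimes B,A)
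\end{equation}
for all $A,B\in\cD(S)$, bounded or not.
By Kempf vanishing, $\ZZ_H=\ZZ$ and $(V_\lambda)_H=0$ for $\lambda\ne0$.

Formula (\ref{eqn:coinv}) shows that $\cK_Z(S)=\Perf(B\hG^Z)\otimes\cD(S)$.
It also shows that this is the base change of $\cD^b\Rep((\hG\rtimes W_F)^Z)$ from $\cD^b\Rep(W_F^Z)$ to $\cD(S)$.
So (S1) gives a monoidal map of diagrams $\cK\to\cD(\Hck)$.
Let
\[
\Sph_Z(S)\subset\cD(\Hck_Z),\qquad\Sph^\spec_Z(S)\subset\QCoh(\Hck_Z^\spec)
\]
be the thick subcategories generated by the $\cS_V\otimes A$ and by the $e_*(V\otimes A)$.
They are diagrams of monoidal categories under $\cK$.

Consider a diagram $\cC$ of $\cK$-modules with a distinguished section $1$.
We say that $M\in\cC_Z(S)$ has \emph{coinvariants} $c(M)\in\cD(S)$ if there is a map $M\to1\otimes c(M)$ inducing
\[
\Hom(c(M)\otimes B,A)\simeq\Hom(M\otimes B,1\otimes A)
\]
for all $A,B$, also after any base change.
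Since representations are dualizable, we have the following criterion.
\begin{itemize}
\item[(FF)] Let $f\colon\cC\to\cC'$ be $\cK$-linear with $f(1)=1$, and let $\cC$ be generated by $1$.
Suppose that for every Weyl module $V$ the objects $1\cdot V$ have coinvariants $c(V)$ and $c'(V)$.
If the induced maps $c'(V)\to c(V)$ are isomorphisms at all geometric points, then $f$ is fully faithful.
\end{itemize}

\begin{lemm}\label{lemm:R}
\begin{enumerate}
\item A Weyl module $V$ of $\hG^Z$ has coinvariants in $\cR_Z(S)$, with stalks $V_{\hG^{Z(s)}}$.
\item For $Z\subset Z^+$, the pullback $\QCoh(BL_Z^+\hG)\to\QCoh(BL_{Z^+}^+\hG)$ is fully faithful.
\end{enumerate}
\end{lemm}
\begin{proof}
By (\ref{eqn:coinv}) the coinvariants are $\colim_aV_{\hG^{\Gamma_a}}$, which proves (1).
For (2), choose a system $\Gamma_a^+$ for $Z^+$.
The images $\Gamma_a\subset\Gamma_a^+$ of $Z\times S$ form a system for $Z$.
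Then $\hG^{\Gamma_a}$ is a direct factor of $\hG^{\Gamma_a^+}$, and Kempf vanishing applies to the other factor.
\end{proof}

For a diagram $\cC$ of $\cD$-modules and a locally closed $Y\subset S$, let $\cC_Z(S)_Y$ consist of the objects $M\otimes\Lambda_Y$.
Call $\cC$ a \emph{crystal} if $\cC_Z(S)_Y\to\cC_Z(Y)$ is an equivalence for every closed subspace $Y$.
By Lemma \ref{lemm:R}, $\cR$ is a crystal.
The diagram $\cK$ is not one, since legs may become equal on $Y$.
The next statement is an analogue of the colimit description of $\Rep(\hG)_{X^I}$ in \cite[\S6]{Ras}.

\begin{prop}\label{prop:univ}
Let $\mathcal B\to\cK$ be a map of diagrams of commutative $\cD$-algebras, and let $\cC$ be a $\mathcal B$-module that is a crystal.
Then restriction identifies the categories of $\mathcal B$-linear maps $\cR\to\cC$ and $\cK\to\cC$.
The same holds for diagrams indexed by the objects under a fixed $(S,Z)$.
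\end{prop}
\begin{proof}
For any $\mathcal B$-module $\cC$ put
\[
\cC_Z^\dagger(S)=\colim_{Y'\subset Y\subset S}\cC_Z(Y)_{Y'}.
\]
The colimit is over pairs of closed subspaces, and is taken in idempotent complete stable categories.
The transition functors shrink $Y$ and enlarge $Y'$.
There is a natural map $\cC\to\cC^\dagger$.
For a crystal it is an equivalence, because the projection $(Y',Y)\mapsto Y'$ is a right adjoint and so is cofinal.
It suffices to prove that $\cK^\dagger\to\cR^\dagger=\cR$ is an equivalence.
Indeed, $f\mapsto f^\dagger$ is then inverse to restriction, and natural transformations are handled by passing to the arrow category of $\cC$.

Filter $S$ by closed subspaces $S_b$ so that on each stratum $\Sigma=S_b\setminus S_{b-1}$ the legs coincide according to a fixed partition of $Z$.
In $\cK_Z(Y)_{Y'}$ and in $\cR_Z(S)$, the inclusion of the objects supported on $S_b$ has both adjoints.
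By (\ref{eqn:coinv}) and Lemma \ref{lemm:R}, they send $V\otimes A$ to $V\otimes i_*i^*A$ and $V\otimes i_*i^!A$, where $i\colon S_b\to S$.
All functors in sight commute with these adjoints.
So the colimit is an iterated recollement, and $\cK^\dagger_Z(S)\to\cR_Z(S)$ is a map of recollements.
It remains to show that
\[
\colim_{Y'\subset Y}\cK_Z(Y)_{Y'\cap\Sigma}\to\cR_Z(S)_\Sigma
\]
is an equivalence.

Let $Y_0\supset\Sigma$ be the closed subspace where the legs in each block of the partition agree.
The functor in the colimit factors through the right adjoint $(Y',Y)\mapsto(Y'\cap Y_0,Y)$, so we may assume $Y'\subset Y_0$.
Among these pairs, those with $Y\subset Y_0$ are cofinal.
If such a $Y$ meets $\Sigma$, then $Z|_Y$ is the set of blocks.
So $\cK_Z(Y)_{Y'\cap\Sigma}=\cR_Z(S)_{Y'\cap\Sigma}$ by Lemma \ref{lemm:R}, and the colimit is $\cR_Z(S)_\Sigma$.
\end{proof}

\subsection{Endofunctors commuting with the other legs}
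Fix $(S,Z)$.
For $(S',Z^+)$ under $(S,Z)$, let $Z^+_U\subset Z^+$ be the set of legs whose graph lies in $U_Z$, and put $\cK^U=\cK_{Z_U^+}(S')$.
Let $\cE_Z(S)$ be the monoidal category of $\cK^U$-linear endomorphisms of the diagram $\cR$, restricted to the objects under $(S,Z)$.
For $y\in Z_U^+$ there is an evaluation map $L_{Z,Z^+}\hG\to y^*\hG$.
So ($*$) gives a monoidal map of diagrams $\Sph^\spec\to\cE$, sending $e_*M$ to $-\otimes M$.

Put $\sA=\Lambda\otimes_\sO\Lambda\in\QCoh(BL_Z^+\hG)$.
This is the ring of functions on the fiber of $L^+_{Z^+}\hG\to L_{Z,Z^+}\hG$.
Its cohomology is the divided power algebra on $P[2]$, and
\begin{equation}\label{eqn:specHom}
\Hom(e_*M,e_*M')=\Hom(\sA\otimes M,M').
\end{equation}

\begin{prop}\label{prop:commutant}
The functor $\Sph^\spec_Z(S)\to\cE_Z(S)$ is fully faithful.
Moreover $\sA$ lies in the subcategory generated by $\cR_Z(S)$ under colimits.
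\end{prop}
\begin{proof}
\emph{Step 1: morphisms in $\cE$.}
Let $\mathcal T$ be the category of lax sections of $(S',Z^+)\mapsto\QCoh(BL^+_{Z^+}\hG)$.
An object is a family $(K_i)$, indexed by the objects under $(S,Z)$, with coherent maps from the pullback of $K_i$ to $K_{i'}$ for $i\to i'$.
The category $\mathcal T$ is presentably symmetric monoidal, and $\QCoh(BL_Z^+\hG)$ is its full subcategory of cartesian sections.

Let $E$ be a $\hG$-equivariant complex on $X$, respectively an augmented $\mathbb E_\infty$-algebra in such complexes.
Define lax sections
\[
\Sigma(E)=\bigoplus_{y\in Z^+\setminus Z^+_U}y^*E,\qquad\text{respectively}\qquad\Pi(E)=\bigotimes_{y\in Z^+\setminus Z^+_U}y^*E .
\]
The transition maps of $\Pi(E)$ use the product when legs merge, and the augmentation when a leg moves into $U_Z$.
Write $\Pi=\Pi(\cO(\hG))$, for the conjugation action.

Let $M,M'\in\cR_Z(S)$.
By Proposition \ref{prop:univ}, morphisms from $-\otimes M$ to $-\otimes M'$ can be computed after restriction to $\cK$.
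They form the limit, over twisted arrows $i\to i'$, of the transformations between the two $\cK_i^U$-linear functors $\cK_i\to\cR_{i'}$.
We have $\cK_i=\cK_i^U\otimes\Perf(BH)$ with $H=\hG^{Z^+\setminus Z^+_U}$, and the coend of $V^\vee\otimes V$ over $\Perf(BH)$ is $\cO(H)$.
So these transformations are the maps $\Pi_i\otimes M\to M'$ over $i'$.
Therefore
\[
\Hom_{\cE}(-\otimes M,-\otimes M')=\Hom_{\mathcal T}(\Pi\otimes M,M').
\]
An element of (\ref{eqn:specHom}) acts through the tautological action of the group $\Spec\sA$ on the objects of $\cR$.
Hence our functor is induced on morphisms by the algebra map $\Pi\to\sA$ given by evaluation at the legs.

\emph{Step 2: replacing $\Pi$ by a cartesian section.}
Call $K\in\mathcal T$ \emph{negligible} if, for every index $i$ and all cartesian sections $M,M'$ on the objects under $i$, one has $\Hom(K\otimes M,M')=0$ there.
Lax sections are generated under colimits by the left Kan extensions of such $M$, and these extensions satisfy the projection formula.
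So the negligible objects form a tensor ideal closed under colimits.
Consider the objects $K$ that admit a map with negligible cone to a cartesian section $K^\natural$.
They are closed under colimits and tensor products, and $K\mapsto K^\natural$ is a symmetric monoidal functor preserving colimits.

We claim that
\begin{equation}\label{eqn:Sigma}
\Sigma(E)^\natural=\gamma_*E(1)[2].
\end{equation}
Work under $i=(S',Z^+)$.
The sum of $y^*E$ over all legs is a left Kan extension from the category of triples $(S'',Z^{++},y\in Z^{++})$.
The triples with $Z^{++}=Z^+\cup\{y\}$ are initial in this category.
The same holds for the legs in $U_Z$.
Hence $\Hom(\Sigma(E)\otimes M,M')$ is the fiber of the restriction of $\Hom(E\otimes M,M')$ from $S'\times X$ to $U_Z$.
Here we work on $BL^+_{Z^+\cup\{y\}}\hG$, with $y$ the universal leg.
This fiber is $\Hom(E\otimes\Lambda_{\Gamma_Z}\otimes M,M')$.
Along $\Gamma_Z$ the leg $y$ does not change the group.
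By Lemma \ref{lemm:R}(2) we may therefore compute on $BL^+_{Z^+}\hG\times X$.
The adjunction $(\pr_\natural,\pr^*)$ now gives $\Hom(\gamma_*E(1)[2]\otimes M,M')$.
Its unit is compatible with base change and tensor products, which proves (\ref{eqn:Sigma}).

The bar resolution writes $\cO(\hG)$ as a geometric realization of free augmented $\mathbb E_\infty$-algebras, on complexes built from finite projective representations by colimits.
The functor $\Pi(-)$ preserves geometric realizations, and sends the free algebra on $E$ to the free algebra on $\Sigma(E)$.
So $\Pi^\natural$ exists and is connective.
For a representation $E$ we have $\gamma_*E\in\cR_Z(S)$, by the filtration in Lemma \ref{lemm:Gamma}.
So $\Pi^\natural$ is built from $\cR_Z(S)$ by colimits.
It remains to show that $\Pi^\natural\to\sA$ is an isomorphism.

\emph{Step 3: comparison of universal properties.}
Step 2 works equally for lax sections of $\cD(S')$, compatibly with forgetting the group action, as one sees on (\ref{eqn:Sigma}).
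We may thus forget the action.
Tensor products are coproducts of $\mathbb E_\infty$-algebras.
So for a sheaf $R$ of connective $\mathbb E_\infty$-algebras on $S$,
\[
\Map(\Pi^\natural,R)=\mathrm{fib}\bigl(\Map_{S\times X}(\cO(\hG),\pr^*R)\to\Map_{U_Z}(\cO(\hG),\pr^*R)\bigr).
\]
By Proposition \ref{prop:affine}, $\sA$ has the same universal property among animated algebras, and $\Pi^\natural\to\sA$ classifies its universal element.

The forgetful functor from animated to connective $\mathbb E_\infty$-algebras has a right adjoint $R\mapsto R^{\mathrm{an}}$, with underlying anima $\Map_{\mathbb E_\infty}(\Lambda[t],R)$ \cite[\S25.1.2]{SAG}.
The $\mathbb E_\infty$-algebra $\Lambda[t]$ is almost of finite presentation \cite[7.2.4.31]{HA}.
So this adjoint preserves filtered colimits of $m$-truncated algebras, and hence commutes with $\pr^*$ on truncated sheaves.
Applying the universal property of $\sA$ to $R^{\mathrm{an}}$ gives $\Map_{\mathbb E_\infty}(\sA,R)=\Map_{\mathbb E_\infty}(\Pi^\natural,R)$ for all truncated $R$.
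Both algebras are connective, so $\Pi^\natural=\sA$.
\end{proof}

\section{Whittaker coefficients over $\Spd C$}\label{sec:whit}
In \S\S\ref{sec:whit}--\ref{sec:point}, the group $G$ is quasi-split and $\Lambda$ contains $\mu_{p^\infty}$.
Fix a pinning over $F$, with torus $T$, unipotent radical $N$ and Weyl group $W$.
Let $\rho$ and $\check\rho$ be the half sums of the positive roots and coroots.
Let $\chi\colon N\to\Ga$ be the sum of the simple root coordinates, and $\psi\colon F\to\mu_{p^\infty}$ a nontrivial smooth character.

For a divisor $D$ on the curve, the sections of $\cO(mD)$ form an extension of the sections of $\cO(mD)/\cO$ by $\underline F$ \cite[\S II.2]{FS}.
Pushing out along $\psi$ gives a multiplicative local system $\cL$ on $L_Z\Ga/L_Z^+\Ga$, natural in $(S,Z)$.
We also write $\cL$ for its pullbacks under $\chi$ to $L_ZN$ and to $L_ZN/L_Z^+N$.

In the rest of this section $S=\Spd C$, there is one leg, $\Lambda$ is a field, and Tate twists are trivialized.
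Let $t$ be a uniformizer of $B^+=B^+_{\mathrm{dR}}$.
The $\underline F$-torsor over $t^{-1}B^+/B^+$ is the Banach--Colmez space of $\cO(1)$, which is connected.
So $\cL$ is nonconstant there.
Being multiplicative, it satisfies
\begin{equation}\label{eqn:vanish}
R\Gamma_c(t^{-m}B^+/B^+,\cL)=0\qquad(m\ge1).
\end{equation}
Put $\sfS_\nu=LN\cdot t^\nu\subset\Gr$ and $\Phi(\cF)=R\Gamma_c(\sfS_0,\cF\otimes\cL)$.

\begin{prop}\label{prop:CS}
\begin{enumerate}
\item $\Phi(\cS_{V_\lambda})=0$ for $\lambda\neq0$.
\item The functor $\Phi(-)^\vee$ on $\cD^\ULA(\Hck)$ is represented by an object $\cQ$ lying in perverse degrees $\le\dim G$.
\end{enumerate}
\end{prop}

\subsection{Semi-infinite orbits}
\begin{lemm}\label{lemm:dim}
Let $V$ be a representation of $\hG$.
For any local system $\mathcal M$ on a locally closed $Y\subset\sfS_\nu$, the complex $R\Gamma_c(Y,\cS_V\otimes\mathcal M)$ lies in degrees $\le\langle2\rho,\nu\rangle$.
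The stalk of $\cS_V$ at $t^\nu$ has Euler characteristic $(-1)^{\langle2\rho,\nu\rangle}\dim V(\nu)$.
\end{lemm}
\begin{proof}
We use the decomposition by galleries, as in \cite{GL}.
An Iwahori orbit in the Schubert cell $\Gr_\lambda$ is the space of minimal galleries of a fixed type.
It is a tower of bundles with fiber $\mathbb A^1\subset\mathbb P^1$ \cite[\S VI.5]{FS}.
The $LN$-orbits cut each of these projective lines into a point and its complement.
Prescribing the $LN$-orbit of each chamber therefore stratifies $\sfS_\nu\cap\Gr_\lambda$ by towers of $\mathbb A^1$- and $\Gm$-bundles.
In the Iwahori orbit of $t^{\nu'}$ exactly one stratum involves no $\Gm$, namely the one containing $t^{\nu'}$.
So $\chi_c(\sfS_\nu\cap\Gr_\lambda)$ is $1$ for $\nu\in W\lambda$ and $0$ otherwise.
Together with (S2) this gives the second claim.

Let $d$ be the largest dimension of a stratum in $\sfS_\nu\cap\Gr_\lambda$.
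Then $H_c^{>2d}$ vanishes for all sheaves on this space.
Moreover $H_c^{2d}(\sfS_\nu\cap\Gr_\lambda,\Lambda)\ne0$: it surjects onto $H_c^{2d}$ of the first closed union of strata that contains one of dimension $d$.
Apply the right t-exactness of $\CT$ to the $!$-extension of $\Lambda[\langle2\rho,\lambda\rangle]$ from $\Gr_\lambda$.
It gives $d\le\langle\rho,\lambda+\nu\rangle$, and the first claim follows.
\end{proof}

\subsection{Iwahori--Whittaker sheaves}\label{ssc:IW}
Put $\cP=t^{-\check\rho}L^+G\,t^{\check\rho}$, conjugation being taken in the adjoint group.
Let $\cJ,\cI'\subset\cP$ be the conjugates of the preimages of $N$ and of the opposite Borel subgroup.
Let $\cI\subset L^+G$ be the preimage of $TN$.
The local system $\cL$ extends from $\cJ\cap LN$ to $\cJ$, through the quotient $N$ of $\cJ$.

Let $\IW$ be the category of $(\cJ,\cL^{-1})$-equivariant complexes on $\Gr$ with finite-dimensional stalks.
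The orbit $O_\mu=\cJ t^\mu$ carries a nonzero such complex exactly when $\mu$ is dominant.
In that case $O_\mu=(\cJ\cap LN)t^\mu\subset\sfS_\mu$.
It is open in $\cP t^\mu$, and is a tower of affine lines of dimension $d_\mu=\langle2\rho,\mu+\check\rho\rangle$.
Let $\Delta_\mu$ and $\nabla_\mu$ be the $!$- and $*$-extensions of $\cL^{-1}[d_\mu]$ from $O_\mu$.
Since $d_0$ is minimal, $\Delta_0=\nabla_0$.

\begin{lemm}\label{lemm:baby}
For $\cF\in\cD^\ULA(\Hck)$ we have $\Phi(\cF)^\vee=\Hom(\Delta_0\star\cF,\nabla_0)$.
\end{lemm}
\begin{proof}
The complex $\Delta_0\star\cF$ is an average of $\cF$ over $(\cJ\cap LN)/L^+N$ against $\cL^{-1}[d_0]$.
The group $\cJ\cap LN$ preserves $\sfS_0$, and $\cL$ is multiplicative.
So $R\Gamma_c(\sfS_0,(\Delta_0\star\cF)\otimes\cL)=\Phi(\cF)[-d_0]$.
On the other hand $\Delta_0\star\cF$ vanishes on $\sfS_0\setminus O_0$, so the left side is its stalk at the base point shifted by $[-2d_0]$.
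\end{proof}

\begin{lemm}\label{lemm:IW}
The $\Delta_\mu$ are perverse, the $\nabla_\mu$ lie in $\IW$, and $\cD^\ULA(\Hck)$ acts on $\IW$.
In the Grothendieck group, $[\Delta_0\star\cS_{V_\lambda}]=\pm[\Delta_\lambda]$.
\end{lemm}
\begin{proof}
Let $\cD_\cI$ and $\cD_{\cI'}$ be the categories of equivariant complexes on $\Gr$ with finite-dimensional stalks.
Their objects are ULA \cite[VI.5.7]{FS}, and they are stable under right convolution.
For either group, let $j_{\nu!}$ and $j_{\nu*}$ be the two extensions of the constant perverse sheaf on the orbit of $t^\nu$.

For a simple affine reflection $s$, let $\sfT_{s!}$ and $\sfT_{s*}$ be left convolution with the two extensions of $\Lambda[1]$ from $\mathbb A^1$ to $\mathbb P^1$.
The usual computations on $\mathbb P^1$ give the following.
The two functors are mutually inverse.
The cone of $\sfT_{s!}M\to\sfT_{s*}M$ is an extension of $M$ and $M[1]$.
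If $s$ enlarges the orbit of $t^\nu$, then $\sfT_{s!}j_{\nu!}=j_{s\nu!}$ and $\sfT_{s*}j_{\nu*}=j_{s\nu*}$.
If $s\nu=\nu$, then $\sfT_{s*}j_{\nu!}=j_{\nu!}[1]$.

In every case $\sfT_{s*}j_{\nu!}$ lies in perverse degrees $\le0$.
So $\sfT_{s*}$ is right t-exact, and its inverse is left t-exact.
Starting from the orbits that are points, we find that all $j_{\nu!}$ and $j_{\nu*}$ are perverse with finite-dimensional stalks.
Let $\epsilon_\nu$ be the class of the $!$-extension of the unshifted constant sheaf on the orbit of $t^\nu$.
The same relations give $\sfT_{s!}\epsilon_\nu=-\epsilon_{s\nu}$.

Let $\sfT\colon\cD_\cI\to\cD_{\cI'}$ be $!$-averaging over $\cI'/(\cI\cap\cI')$, shifted by the dimension.
It is a composite of functors $\sfT_{s!}$ and a translation.
So it is an equivalence, $\sfT^{-1}$ is right t-exact, and $\sfT\epsilon_\nu=\pm\epsilon_\nu$ with a sign independent of $\nu$.
Since $\cI'\cap L^+G\subset\cI$, we have $\sfT\delta=j_{0!}$.

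Let $\Xi$ be the $!$-extension of $\cL^{-1}[\dim N]$ from the open $\cJ$-orbit in the flag variety $\cP/\cI'$.
No other orbit, and no orbit in a proper partial flag variety, carries a $(\cJ,\cL^{-1})$-equivariant sheaf.
So $\Xi$ is also the $*$-extension, and its pushforward along each simple $\mathbb P^1$-fibration vanishes.
Put $\sfA=\Xi\star-$ on $\cD_{\cI'}$.
It commutes with Verdier duality, up to inverting $\psi$.
For the simple reflections $s$ of $\cP$ we have $\sfA\sfT_{s!}\simeq\sfA$, and $\sfA j_{\nu!}=0$ if $s\nu=\nu$.
These reflections act by $w\cdot\nu=w(\nu+\check\rho)-\check\rho$.
For dominant $\mu$, the map $\cP\times^{\cI'}\cI't^\mu\to\cP t^\mu$ is an isomorphism.
Hence
\begin{equation}\label{eqn:A}
\sfA j_{w\cdot\mu\,!}=\Delta_\mu,\qquad\sfA j_{w\cdot\mu\,*}=\nabla_\mu\qquad(\mu\text{ dominant},\ w\in W),
\end{equation}
and $\sfA$ kills the remaining $j_{\nu!}$ and $j_{\nu*}$.
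So $\sfA$ is a t-exact functor to $\IW$ whose image generates.
It commutes with right convolution.
This proves the first sentence of the lemma.

Finally $\Delta_0\star\cF=\sfA\sfT\cF$.
By Lemma \ref{lemm:dim}, the class of $\sfT\cS_{V_\lambda}$ is $\pm\sum_\nu\dim V_\lambda(\nu)\,\epsilon_\nu$.
We have $\sfA\epsilon_{w\cdot\nu}=\mathrm{sgn}(w)\sfA\epsilon_\nu$.
By Weyl's character formula, $\sfA$ sends this class to $\pm\sfA\epsilon_\lambda=\pm[\Delta_\lambda]$.
\end{proof}

In particular $\IW$ has a perverse t-structure whose heart has finite length.
Its simple objects $\mathrm{IC}_\mu$ are indexed by the dominant $\mu$.

\subsection{Proof of Proposition \ref{prop:CS}}
\begin{proof}[Proof of (1)]
Put $\Upsilon(V)=\Delta_0\star\cS_V$.
By Lemma \ref{lemm:baby} it suffices to show that $\Upsilon(V_\lambda)\simeq\Delta_\lambda$.

\emph{Step 1: $\Upsilon(V)$ is perverse.}
The stalk of $\Delta_\mu\star\cS_V$ at $t^\nu$ has the form
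\[
R\Gamma_c(t^{-\nu}O_\mu,\mathrm{sw}^*\cS_V\otimes\mathcal M)[d_\mu],
\]
where $\mathrm{sw}$ is the inversion of $\Hck$ and $\mathcal M$ is a local system.
Since $t^{-\nu}O_\mu\subset\sfS_{\mu-\nu}$, this lies in degrees $\le-d_\nu$ by Lemma \ref{lemm:dim}.
So $-\star\cS_V$ is right t-exact.
It is right adjoint to $-\star\cS_{V^\vee}$, so it is t-exact.
If the weights of $V$ are $\le\lambda$, the same formula shows that $\Upsilon(V)$ contains $\mathrm{IC}_\lambda$ with multiplicity $\dim V(\lambda)$, and otherwise only $\mathrm{IC}_\nu$ with $\nu<\lambda$.
In particular $\Upsilon$ is exact and faithful.

\emph{Step 2: $\Upsilon$ is full.}
By duality and Lemma \ref{lemm:baby}, it suffices to embed $H^0\Phi(\cS_V)^\vee$ in the space of $\hG$-invariant functionals on $V$.
This concerns only the neutral component of $\Gr$, so we may assume that $G$ is adjoint.

Let $u=(u_i)\colon\sfS_0\to\prod_iL\Ga/L^+\Ga$ be given by the simple root coordinates, and put $K=u_!\cS_V$.
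The $L^+T$-orbits $Y_m$ in the target are indexed by the tuples $m=(m_i)$ of pole orders.
They have dimension $|m|=\sum m_i$ and connected stabilizers, so the cohomology sheaves of $K$ are constant on them.
By Lemma \ref{lemm:dim}, $R\Gamma_c(Y_m,K)$ lies in degrees $\le0$.
Hence $K|_{Y_m}$ lies in degrees $\le-2|m|$.
For $m\ne0$, (\ref{eqn:vanish}) gives $H_c^{2|m|}(Y_m,\cL)=0$.
It follows that
\[
H^0\Phi(\cS_V)=H^0_c(u^{-1}(0),\cS_V).
\]
By Lemma \ref{lemm:dim} again, the restriction maps
\[
V(0)=H_c^0(\sfS_0,\cS_V)\to H_c^0(u_i^{-1}(0),\cS_V)\to H_c^0(u^{-1}(0),\cS_V)
\]
are surjective.
Let $M_i$ be the Levi subgroup of the $i$-th simple root.
The middle term is $H^0$ of the stalk, at the base point, of the constant term of $\cS_V$ along $M_i$.
A functional on it is a morphism from this constant term to $\delta$, that is, an $\widehat M_i$-invariant functional on $V$.
So a functional on the last term gives one on $V(0)$ whose extension by zero to $V$ is invariant under all $\widehat M_i$.
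These subgroups generate $\hG$.
(Compare the use of Levi subgroups in \cite{BG}.)

\emph{Step 3: conclusion.}
We claim that $\Upsilon$ sends the simple module of highest weight $\lambda$ to $\mathrm{IC}_\lambda$.
By induction and Step 2, the image has no subobject and no quotient $\mathrm{IC}_\nu$ with $\nu<\lambda$.
It contains $\mathrm{IC}_\lambda$ once, so it is simple.

Now consider the adjunction map $\Delta_\lambda\to\Upsilon(V_\lambda)$.
A nonzero cokernel would have a quotient $\mathrm{IC}_\nu$ with $\nu<\lambda$.
By Step 2 this would give a nonzero map from $V_\lambda$ to a simple module of smaller highest weight, which is impossible.
So the map is a surjection of perverse sheaves.
By Lemma \ref{lemm:IW} they have the same class, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of (2)]
The stalk of $\sfA M$ at the base point is the compactly supported cohomology, over $N$, of a pullback of $M$ twisted by a local system.
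So $M\mapsto\Hom(\sfA M,\nabla_0)$ is represented by an $\cI'$-equivariant complex $\cQ'$, namely a $*$-pushforward from $N$.
It has quasi-compact support.

By (\ref{eqn:A}), $\Hom(j_{\nu!},\cQ')$ is $0$ or $\Lambda$ in degree $0$.
Up to the perverse shift, this is the $T$-equivariant cohomology of the $!$-restriction of $\cQ'$ to the orbit of $t^\nu$.
By the Gysin sequence, the fiber of this restriction is the Koszul complex of $r=\dim T$ classes of degree two on it.
So $\cQ'$ is a finite extension of objects $j_{\nu*}[-m]$ with $0\le m\le r$.
These are shifted perverse sheaves, so $\sfT^{-1}\cQ'\in\cD_\cI$ lies in perverse degrees $\le r$.

Let $\cQ$ be the pushforward of $\sfT^{-1}\cQ'$ along $\cI\backslash\Gr\to\Hck$.
The fibers of this map are flag varieties.
So $\cQ$ is ULA and lies in perverse degrees $\le r+2\dim N=\dim G$.
Finally $\Hom(\cF,\cQ)=\Hom(\sfA\sfT\cF,\nabla_0)=\Phi(\cF)^\vee$.
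\end{proof}

\section{Construction of the derived Satake functor}\label{sec:functor}
We return to arbitrary $(S,Z)$.
At a geometric point $s$, the fiber of $\Gr_Z$ is a product of Grassmannians indexed by $Z(s)$.
We write $\sfS_\mu$ for a product of semi-infinite orbits.
If all components of $\mu$ are dominant, then $\cL$ descends to $\sfS_\mu$.
Let $\mathcal N_Z(S)\subset\cD(\Gr_Z)$ consist of the $M$ with $R\Gamma_c(\sfS_\mu,M_s\otimes\cL)=0$ for all $s$ and all dominant $\mu$.
Put
\[
\Whit_Z(S)=\cD(\Gr_Z)/\mathcal N_Z(S),
\]
the idempotent completed Verdier quotient.
This is a diagram of $\cD$-modules.
It is a crystal, since pullback and pushforward along a closed subspace preserve $\mathcal N$.
Let $\Phi(M)\in\cD(S)$ be the $!$-pushforward of $M\otimes\cL$ from $L_ZN/L_Z^+N$.

\begin{lemm}\label{lemm:Whit}
The action of $\Sph$ descends to $\Whit$.
With respect to the section $\delta$, every $M\in\cD(\Gr_Z)$ has coinvariants $\Phi(M)$ in $\Whit_Z(S)$.
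\end{lemm}
\begin{proof}
Let $t$ be an equation of the divisor $\sum_{y\in Z}y$, and put $N_m=t^{-2m\check\rho}L_Z^+N\,t^{2m\check\rho}$.
These pro-unipotent groups exhaust $L_ZN$.
The $(N_m,\cL^{-1})$-equivariant complexes form a full subcategory of $\cD(\Gr_Z)$; cf.\ \cite[VI.4.1]{FS}.
Its inclusion has a left adjoint $\Av_m$, given by $\natural$-pushforward along the action of a finite-dimensional quotient.
It commutes with base change and with right convolution.

Fix $M$.
For large $m$, uniformly in $s$, the support of $M_s$ lies in $\bigcup_\mu N_mt^\mu$.
The stalk of $\Av_mM$ at $t^\mu$ is then a shift of $R\Gamma_c(\sfS_\mu,M_s\otimes\cL)$ if $\mu$ is dominant.
Otherwise it is zero, because $\cL$ is nonconstant on the stabilizer.
So $M\in\mathcal N$ if and only if $\Av_mM=0$ for large $m$.
This proves the first claim.
It also shows that
\[
\Hom_{\Whit}(M,M')=\colim_m\Hom(\Av_mM,\Av_mM').
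\]

Let $a\colon N_m/L_Z^+N\to\Gr_Z$ be the immersion and $b$ the projection to $S$.
Then $\Av_m(\delta\otimes A)=a_!(\cL^{-1}\otimes b^!A)$.
Consider the closed subspace of $\Gr_Z$ consisting of the $g$ such that $g^{-1}v$ has no pole for every highest weight vector $v$ of a representation of $G$.
It contains $L_ZN/L_Z^+N$ as an open subspace, and the complement meets no $\sfS_\mu$ with $\mu$ dominant.
For large $m$ the complex $\Av_mM$ vanishes on this complement, so we may replace $a_!$ by $a_*$.
We obtain
\[
\Hom_\Whit(M,\delta\otimes A)=\Hom(M,a_*(\cL^{-1}\otimes b^!A))=\Hom(\Phi(M),A).
\]
The functor $\Phi$ is $\cD(S)$-linear and commutes with base change.
\end{proof}

By Proposition \ref{prop:univ}, the map $V\mapsto\delta\star\cS_V$ extends to a $\cK$-linear map $\Psi\colon\cR\to\Whit$.

\begin{prop}\label{prop:Theta}
The map $\Psi$ is fully faithful.
There is a map $\Theta\colon\Sph\to\Sph^\spec$ of diagrams of $\cD$-linear monoidal categories under $\cK$, together with $\cK^U$-linear isomorphisms
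\begin{equation}\label{eqn:intertwine}
\Psi(M\star\Theta\cF)\simeq\Psi(M)\star\cF .
\end{equation}
\end{prop}
\begin{proof}
Apply (FF), using Lemmas \ref{lemm:R} and \ref{lemm:Whit}.
At a geometric point it is enough to consider $V=\boxtimes_{x\in Z(s)}V_{\lambda_x}$.
If $V$ is trivial, the map of coinvariants is the identity of $\Lambda$.
Otherwise $V_{\hG^{Z(s)}}=0$.
Every geometric point of $X$ factors through $\Spd C$.
So $\Phi(\cS_V)=0$ as well, by the K\"unneth formula and Proposition \ref{prop:CS}(1) for the residue fields of $\Lambda$.

The action of $\Sph$ preserves the image of $\Psi$, since its generators do.
So $\Sph_Z(S)$ acts on $\cR_{Z^+}(S')$ for all $(S',Z^+)$ under $(S,Z)$.
The graphs of $Z$ and $Z_U^+$ are disjoint, so the monoidality of the exterior product makes this action $\cK^U$-linear.
We obtain a monoidal map of diagrams $\Sph\to\cE$.
By (S1) and the $\cK$-linearity of $\Psi$, its restriction to $\cK$ is the action by tensor product.
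So it lands in the image of $\Sph^\spec$.
By Proposition \ref{prop:commutant} it factors uniquely through $\Sph^\spec$.
\end{proof}

\section{Derived Satake equivalence over $\Spd C$}\label{sec:point}
In this section $S=\Spd C$, there is one leg $x$, $\Lambda$ is a field, and Tate twists are trivialized.
Thus $H^*(\sO)$ is the exterior algebra on $\hg^*$, placed in degree $-1$.

\begin{thm}\label{thm:point}
The functor $\Theta\colon\cD^\ULA(\Hck)\to\Coh^\ULA(\Hck^\spec)$ is an equivalence.
\end{thm}

Put $\Omega=h_{2*}\Theta\colon\cD^\ULA(\Hck)\to\Perf(B\hG)$.
It sends $\cS_V$ to $V$.
So it is t-exact, and $H(\cF):=H^*(\Omega\cF)$ is the graded representation attached to the perverse cohomology of $\cF$.
It carries an action of $\hg^*$ of degree $-1$.

By (\ref{eqn:intertwine}) and Lemma \ref{lemm:Whit}, we have $\Hom(\Omega\cF,\Lambda)=\Phi(\cF)^\vee=\Hom(\cF,\cQ)$.
So $\Omega$ has the right adjoint $V\mapsto\cQ\star\cS_V$.
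Put $Q=H(\cQ)$.
By t-exactness and Proposition \ref{prop:CS}(2), $Q$ lies in degrees $[0,\dim G]$, and $Q^0=\Lambda$.
The unit of the adjunction gives a $\hg^*$-linear map
\begin{equation}\label{eqn:unit}
H(\cF)\to Q\otimes H(\cF),
\end{equation}
where $\hg^*$ acts on the target through $Q$ only.
Its component in $Q^0\otimes H(\cF)$ is the identity.

\subsection{Two orders of convolution}
Let $Y$ be an \'etale neighborhood of $x$ in $\Spd C\times X$ whose map to $X$ splits $G$ and makes $\hG$ constant.
Choose it with a single point $i\colon\Spd C\to Y$ above $x$, and let $Y^\circ$ be the complement of this point.
Over $Y$ we have the fixed leg $x$ and a moving leg $y$.
Since $Y$ is smooth, $i^!\Lambda=\Lambda[-2]$.
Hence $i^!=i^*[-2]$ on complexes that are ULA over $Y$.

Suppose that two locally constant complexes on $Y$ are identified over $Y^\circ$.
The identification of their cohomology sheaves extends to $Y$.
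The two connecting maps $H^m\to H^{m-1}[2]$ then differ by a class with support at $x$, that is, by a map $i^*H^m\to i^*H^{m-1}$.
We call the sum of these maps the \emph{residue}.
The same definition applies to ULA complexes on the Hecke stack over $Y$, using perverse cohomology.
Residues are preserved by $\cD(Y)$-linear functors that respect the truncations of the two complexes.

Let $V$ be a representation of $\hG$ and $\cF\in\cD^\ULA(\Hck)$.
The complexes $\cF_x\star\cS_{V,y}$ and $\cS_{V,y}\star\cF_x$ are identified over $Y^\circ$.
Their residue is an endomorphism $\res(V,\cF)$ of degree $-1$ of $V\otimes H(\cF)$.

\begin{lemm}\label{lemm:res}
Let $(v_a)$ and $(\xi_a)$ be dual bases of $\hg$ and $\hg^*$.
Up to a universal sign, $\res(V,\cF)=\sum_av_a\otimes\xi_a$.
\end{lemm}
\begin{proof}
Apply $\omega\Psi^{-1}(\delta\star-)$, and let $M$ be the $\sO$-module $\omega\Theta\cF$.
By (\ref{eqn:intertwine}) the two complexes become $V\otimes M$ and $\mathcal V\otimes_\sO M$.
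Here $\mathcal V$ is the $\sO$-module on $Y$ associated with $V$ and the universal torsor of Proposition \ref{prop:affine}.
They are identified through the trivialization of this torsor over $Y^\circ$.
By naturality for maps $\sO[m]\to M$, it suffices to compute the residue for $M=\sO$ in degree $0$.
There it is given by the class of the torsor over $\tau_{\le1}\sO$ in $H^2_x(Y,\hg\otimes\hg^*)$.
By construction this class is $\sum_av_a\otimes\xi_a$.
\end{proof}

\begin{lemm}\label{lemm:faithful}
The action $\hg^*\otimes Q^1\to Q^0$ induces a surjection $Q^1\to\hg$.
\end{lemm}
\begin{proof}
Let $\mathfrak a\subset\hg^*$ be the annihilator of $Q^1$.
It is a subrepresentation, and by (\ref{eqn:unit}) it kills every $H(\cF)$.
We must show that $\mathfrak a=0$.

\emph{Step 1: a Chern class.}
The line bundle $\mathscr N=\cO(y)|_x$ on $Y$ is trivialized over $Y^\circ$ by its canonical section.
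We claim that its class $c\in H^2_x(Y,\Lambda)=\Lambda$ is nonzero.
Pull back along the map to $X$ from the space of nonzero sections of $\cO(1)$.
There $\cO(y)=\cO(1)$, and the canonical section is evaluation at $x$.
Evaluation is an $\underline F$-torsor over $\mathbb A^1$.
Near a point above $0$, it is a torsor under a pro-$p$ group over a neighborhood of $0$.
Pullback along such a torsor is injective on cohomology with supports, by averaging.
The pullback of $c$ is the pullback of the class of $0\in\mathbb A^1$, so it is nonzero.

\emph{Step 2: $\mathfrak a$ has no zero weight.}
Let $\lambda$ be regular antidominant.
The stratum of $t^\lambda$ in $\Hck$ maps to $BT$.
Let $\cF$ be the $!$-extension from this stratum of the pullback of $(*\to BT)_*\Lambda$.
The lowest weight space $H(\cF)(\lambda)$ is a shift of $H^*(T)$.
Let $V$ be simple with lowest weight $\mu$.
We compute $\res(V,\cF)$ in weight $\lambda+\mu$ by applying the corresponding summand of $\CT$.

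On both convolutions this summand is restriction to the section $t_x^\lambda t_y^\mu$, over which the convolution map is an isomorphism.
In one order, the modification at $x$ is applied to the trivial $T$-bundle.
In the other, it is applied to $\mu(\cO(\pm y))$.
Up to a common invertible factor, we thus get the relative cohomology of the trivial $T$-torsor on $Y$ and that of $\mu(\mathscr N^{\pm1})$.
Their residue $H^1(T)=X^*(T)\otimes\Lambda\to H^0(T)$ is $\pm c\mu$.
By Lemma \ref{lemm:res}, it is also the action of $\pm\mu\in\hT^*=\hg^*(0)$.
The antidominant $\mu$ span $\hT^*$, so $\hT^*$ acts faithfully.

\emph{Step 3: $\mathfrak a$ has no root as a weight.}
By Step 2, $\mathfrak a^\perp$ is an ideal of $\hg$ containing $\hT$.
If $G$ is semisimple and simply connected, then $\hG$ is adjoint, and every root is nonzero on $\hT$.
So $\mathfrak a^\perp=\hg$ in this case.

In general let $r\colon\Hck_{G_{\mathrm{sc}}}\to\Hck_G$ come from the simply connected cover of $G_{\mathrm{der}}$.
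Let $\cQ_{\mathrm{sc}}$ be the object $\cQ$ for $G_{\mathrm{sc}}$, and put $\cF={}^p\tau^{\le1}r_*\cQ_{\mathrm{sc}}$.
On the neutral component, $r^*$ is t-exact and an equivalence on hearts.
So $H^0(\cF)=\Lambda$, and there is an exact sequence
\[
0\to\pH^1(r_*\delta)\to\pH^1(\cF)\to\pH^1(\cQ_{\mathrm{sc}})\to\pH^2(r_*\delta).
\]
The terms involving $r_*\delta$ are finite sums of copies of $\delta$.
Hence $\cF$ is ULA, and $r^*\cF\to\cQ_{\mathrm{sc}}$ is bijective on $H^0$ and on the nonzero weight spaces of $H^1$.
By the case already treated, every root vector of $\hg_{\mathrm{ad}}^*$ acts nontrivially on $H(r^*\cF)=H(\cF)$.

Pullback by $r$, with two legs, commutes with both convolutions when $V$ is a representation of $\hG_{\mathrm{ad}}$.
So $\res(V,r^*\cF)=\res(V,\cF)$.
Taking $V$ faithful in Lemma \ref{lemm:res}, we see that $\hg_{\mathrm{ad}}^*$ acts through $\hg^*_{\mathrm{ad}}\to\hg^*$.
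This map is bijective on root spaces.
\end{proof}

\subsection{Proof of Theorem \ref{thm:point}}
Trivialize the universal $L^+\hG$-torsor on $\Gr^\spec=\Spec\sO$, compatibly with the base point.
Convolution is then computed by a map $\Gr^\spec\times\Gr^\spec\to\Gr^\spec$ that is the identity on both axes.
Since $\Theta$ is monoidal, $H(\cF\star\cF')=H(\cF)\otimes H(\cF')$, and $\xi\in\hg^*$ acts by $\xi\otimes1+1\otimes\xi$.
The object $\cQ$ is the internal endomorphism algebra of $\delta\in\Whit$.
So $Q$ has a unital product for which $\hg^*$ acts by graded derivations.

Let $n=\dim G$, and let $\xi_1,\dots,\xi_n$ be a basis of $\hg^*$.
By Lemma \ref{lemm:faithful} there are $q_a\in Q^1$ with $\xi_aq_b=\delta_{ab}$.
If $q\in Q^m$ is killed by $\hg^*$, then
\[
\xi_n\cdots\xi_1\bigl(q_1(q_2(\cdots(q_nq)))\bigr)=q.
\]
For $m>0$ the product lies in $Q^{m+n}=0$, so $q=0$.
Thus the socle of $Q$ over $\bigwedge\hg^*$ is $Q^0$.
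For $q=1$, the formula shows that $Q$ contains a free module of rank one.

The counit $\Omega\cQ\to\Lambda$ corresponds to an $\sO$-linear map $\Theta\cQ\to\sO^\vee$.
On cohomology it is injective on the socle, hence injective, hence bijective by dimension.
It follows that $\Theta$ is an isomorphism on $\Hom(\cF,\cQ)$ for all $\cF$.
By duality it is an isomorphism on $\Hom(\cF,\cQ\star\cS_V)$ for all $V\in\Perf(B\hG)$.

Let $\cF'$ lie in perverse degrees $\ge m$.
By (\ref{eqn:unit}), the cone of the unit $\cF'\to\cQ\star\cS_{\Omega\cF'}$ lies in perverse degrees $\ge m+1$.
Replacing $\cF'$ by the fiber of the unit does not change the cone of
\[
\Hom(\cF,\cF')\to\Hom(\Theta\cF,\Theta\cF').
\]
Iterating, we find that this cone lies in arbitrarily high degrees, so it is zero.
Finally $\Theta$ is essentially surjective, since by truncation the objects $e_*V$ generate the target.
\qed

\section{Derived Satake equivalence over $(\Div^1)^I$}\label{sec:global}
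\subsection{Quasi-split case}
\begin{prop}\label{prop:equiv}
Let $G$ be quasi-split and $\Lambda$ any of our torsion rings.
There is an equivalence $\Theta\colon\Sph\simeq\Sph^\spec$ of diagrams of $\cD$-linear monoidal categories under $\cK$.
\end{prop}
\begin{proof}
First let $\Lambda$ contain $\mu_{p^\infty}$.
The functor of Proposition \ref{prop:Theta} hits the generators, so it suffices to verify (FF).
Let $b\colon BL_Z^+G\to S$ be the projection.
By \cite[VI.4.1]{FS} we may replace $L_Z^+G$ by a cohomologically smooth quotient, so $b_\natural$ exists.
Then $\cS_V$ has coinvariants, given by $b_\natural$ of its restriction to the unit section.
On the spectral side, $e_*V$ has the coinvariants of $\sA\otimes V$, by (\ref{eqn:specHom}).
These exist by Lemma \ref{lemm:R} and the last claim of Proposition \ref{prop:commutant}.

At a geometric point, both Hecke stacks are products over the distinct legs.
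For $V=\boxtimes_xV_x$, the universal map to the coinvariants is on each side the convolution of the universal maps for the $V_x$.
Since $\Theta$ is monoidal and natural in $Z$, we are reduced to one leg.
By naturality in $S$ and $\Lambda$, we are further reduced to $\Spd C$ and a field.
This case follows from Theorem \ref{thm:point}.

Now let $\Lambda=\cO_L/\varpi^n$ and $\Lambda'=\Lambda\otimes_{\ZZ[\mu_{p^3}]}\ZZ[\mu_{p^\infty}]$.
The group $\mathsf G=1+p^3\ZZ_p$, taken discrete, acts on $\Lambda'$, and $a\in\mathsf G$ changes $\psi$ into $\psi(a\,\cdot)$.
Conjugation by $(2\check\rho)(a^{1/2})\in T(F)$ multiplies $\chi$ by $a$.
Combining the action on coefficients with left translation by these elements or their inverses gives an action of $\mathsf G$ on $\Whit$.
It fixes $\delta$, and is semilinear for the action on $\Sph$ through coefficients alone.
So the construction of $\Theta$ over $\Lambda'$ is $\mathsf G$-equivariant.

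For any $\Lambda$-linear object $M$ we have $(M\otimes\Lambda')^{h\mathsf G}=M$.
Indeed, if $a$ is a topological generator, then $a-1$ is invertible on a complement of $\Lambda$ in $\Lambda'$; and $\mathsf G$ is abelian and uniquely $\ell$-divisible.
So on both sides the category over $\Lambda$ embeds fully faithfully in the $\mathsf G$-invariants of the category over $\Lambda'$.
Both images are generated by the image of $\cK$.
Hence $\Theta$ descends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
By descent we may assume that $S$ is a test space.
We claim that $\cD^b$ and $\QCoh^b$ are the thick subcategories generated by the $\cS_V\otimes A$ and by the $e_*(V\otimes A)$, with $A$ bounded.
By excision it suffices to consider objects supported on a stratum $\Sigma$ where the legs coincide according to a fixed partition.

Over $\Sigma$, each Schubert stratum of $\Hck_Z$ is the classifying stack of a connected group.
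So the cohomology sheaves of a complex on it are pulled back from $\Sigma$.
Induction on the support proves the claim for $\cD^b$.

An object $\mathcal M\in\QCoh^b$ is a finite extension of the objects $e_*H^m(\mathcal M)[-m]$, since $\sO$ is connective with $H^0(\sO)=\Lambda$.
Over $\Sigma$, each $M=H^m(\mathcal M)$ is a sheaf with an action of a fixed power of $\hG$.
Choose a finite saturated set of weights containing those of $M$, and a maximal element $\lambda$ of it.
The kernel and cokernel of $V_\lambda\otimes M(\lambda)\to M$ have weights in a smaller saturated set.
Induction proves the claim, and shows that $H^m(\mathcal M)\in\cR_Z(S)$.

So $\Theta$ restricts to $\cD^b\simeq\QCoh^b$.
The functors $\CT\circ\Theta^{-1}\circ e_*$ and $\omega$ from $\cR$ to $\cD$ agree on $\cK$ by (S2).
They are therefore isomorphic, by Proposition \ref{prop:univ}.
It follows that
\begin{equation}\label{eqn:CT}
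H^m(\CT\cF)\simeq H^m(\omega\Theta\cF)\qquad(\cF\in\cD^b).
\end{equation}
By (S2), $\Theta$ is t-exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for quasi-split $G$]
Let $\Lambda=\cO_L/\varpi^n$, with residue field $\kappa$, and let $S$ be a test space.
A bounded complex on $S$ is locally constant with perfect fibers if and only if two conditions hold.
Its cohomology sheaves must be locally constant and finitely generated, and its derived tensor product with $\kappa$ must be bounded.
By (\ref{eqn:CT}), the first condition holds for $\CT\cF$ if and only if it holds for $\omega\Theta\cF$.
The second condition says that $\cF\otimes\kappa\in\cD^b$, respectively that $\Theta(\cF\otimes\kappa)\in\QCoh^b$.
These are equivalent too.

By (S2), $\Theta$ thus restricts to $\cD^\ULA\simeq\Coh^\ULA$ over every test space.
It is natural in $(S,Z)$ and in $\Lambda$.
So we may take the limit over the test spaces mapping to $X^I$ or to $(\Spd\breve E)^I$, and pass to the other coefficient rings as in \S\ref{ssc:fund}.
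The fusion product is the convolution of the images under $I,J\to I\sqcup J$, so it is preserved.
\end{proof}

\subsection{General case}\label{ssc:general}
Let $G^*$ be the quasi-split inner form of $G$.
It has the same dual group, and hence the same spectral Hecke stack.

Suppose that the center of $G$ is connected.
Then $G=G_b^*$ for a basic element $b$ \cite[Proposition 10.4]{Kot}.
On the curve, $G$ is the automorphism group of the $G^*$-bundle $\mathcal E_b$ \cite[\S III.4.1]{FS}.
Twisting by $\mathcal E_b$ identifies the groupoids $\Hck_G$ and $\Hck_{G^*}$, naturally in the legs and compatibly with (\ref{eqn:FS}).
This completes case (a).

For case (b), let $d$ be the order of the center of $G_{\mathrm{der}}$, and put $G'=G_{\mathrm{ad}}\times G/G_{\mathrm{der}}$.

\begin{lemm}\label{lemm:isogeny}
Let $r\colon\Hck_{G}\to\Hck_{G'}$ be the natural map over $X^I$, and suppose that $d\in\Lambda^\times$.
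Then $r^*$ is a monoidal equivalence, natural in $I$, from the ULA complexes supported on the image of $r$ to $\cD^\ULA(\Hck_G,\Lambda)$.
\end{lemm}
\begin{proof}
The map $\Gr_G\to\Gr_{G'}$ is ind-proper and injective, so it is a closed immersion.
The map $L^+G\to L^+G'$ is surjective.
Its kernel is \'etale, with finite abelian fibers killed by $d$.
Over its image, $r$ is thus the base change of the gerbe $BL^+G\to BL^+G'$.
In particular $r^*$ is monoidal.

With torsion coefficients we have $\Hom(r^*\cF,r^*\cF')=\Hom(r_\natural\Lambda\otimes\cF,\cF')$.
On the image of $r$, the cone of $r_\natural\Lambda\to\Lambda$ lies in negative degrees, and its cohomology is killed by $d$.
A compatible system of ULA complexes modulo $\varpi^n$ over $(\Spd\breve E)^I$ has uniformly bounded Tor-amplitude.
So in each degree the cone of $r^*$ on $\Hom$ is killed by a power of $d$ that does not depend on $n$.
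This gives full faithfulness for all our rings $\Lambda$.

The kernel of $L^+G\to L^+G'$ acts trivially on perverse sheaves, because $L^+G$ is connected and the total cohomology functor is faithful \cite[\S VI.7]{FS}.
So perverse sheaves descend along $r$.
If $\ell\nmid d$, it follows that all bounded complexes descend.

For $\Lambda=L$, let $(\cF_n)$ be a compatible system with top perverse degree $m$.
The system $(\pH^m\cF_n)$ is an extension of a flat ULA perverse sheaf by one killed by a power of $\ell$.
The fiber of the map from $(\cF_n)$ to it has smaller amplitude.
Both assertions are checked locally on the base after applying $\CT$, where they concern lisse complexes.
So over $L$ every ULA complex is a finite extension of shifted Satake sheaves, and hence descends.
\end{proof}

The group $G'$ has connected center.
The identification of $\Hck_{G'}$ with $\Hck_{(G^*)'}$ preserves relative positions, so it matches the images of $\Hck_G$ and $\Hck_{G^*}$.
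Applying Lemma \ref{lemm:isogeny} to $G$ and to $G^*$ reduces case (b) to the quasi-split case.
This completes the proof of Theorem \ref{thm:main}.

\begin{rmk}\label{rmk:oneleg}
For one leg, $\sO$ has the cohomology of the exterior algebra on $\hg^*(1)$ in degree $-1$.
Its Koszul dual $\sA^\vee$ has cohomology $\Sym(\hg(-1)[-2])$.
By (\ref{eqn:specHom}),
\[
\Hom(\cS_V,\cS_{V'})=\Hom_{\hG\rtimes W_F}(V,V'\otimes\sA^\vee).
\]
This is the sense in which Theorem \ref{thm:main} is Koszul dual to (\ref{eqn:Bando}).
The formulation (\ref{eqn:Bando}) also expresses the formality of this algebra over $\Qlb$, which we do not reprove.
\end{rmk}

\subsection{Failure for an inner form}
\begin{prop}\label{prop:counter}
Let $\Lambda=\cO_L/\varpi$, and let $D$ be the division algebra of endomorphisms of the bundle $\cO(1/\ell)$.
For $G=\mathrm{SL}_1(D)$ and $|I|=1$, there is no equivalence $\cD^\ULA(\Hck_{G,X})\simeq\Coh^\ULA(\Hck^\spec_{\hG,X})$ that is linear over the locally constant complexes and extends (\ref{eqn:FS}).
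\end{prop}
\begin{proof}
First consider $\mathrm{GL}_\ell$.
Let $V=\mathfrak{gl}_\ell^*$, and let $\mathrm{ev}\colon V\to\Lambda$ be evaluation at the identity matrix.
The augmentation ideal of $\sA$ has top cohomology $V(1)$, in degree $-2$.
By Theorem \ref{thm:main} and (\ref{eqn:specHom}), the projection onto it gives a map $\eta\colon\delta\to\cS_V(1)[2]$.
The composite $\mathrm{ev}\circ\eta$ is nonzero over $\Spd C$.
So in $H^2(BL^+\mathrm{GL}_\ell,\Lambda(1))$ we have
\[
\mathrm{ev}\circ\eta=a\,c_1+b,\qquad a\in\Lambda^\times,\quad b\in H^2(X,\Lambda(1)).
\]

Now let $G$ be $\mathrm{SL}_\ell$ or $\mathrm{SL}_1(D)$.
Its bundles on the curve are the vector bundles of rank $\ell$ with determinant $\cO$, respectively $\cO(1)$.
Pull back along $\Hck_G\to\Hck_{\mathrm{GL}_\ell}$.
Then $\mathrm{ev}\circ\eta$ becomes multiplication by $b$, respectively by $a\theta+b$.
Here $\theta\in H^2(X,\Lambda(1))$ is the Chern class of the restriction of $\cO(1)$ to the universal divisor.

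Suppose that an equivalence exists for $G$.
Composing it with $h_{2*}$, we see that this class factors through $\mathrm{ev}\colon V\to\Lambda$ in $\QCoh(B\hG)$.
But $R\Gamma(\mathrm{PGL}_\ell,V)$ is the line spanned by the trace, and $\mathrm{ev}(\mathrm{tr})=\ell=0$.
So the class vanishes.

Theorem \ref{thm:main} for $\mathrm{SL}_\ell$ therefore gives $b=0$, and an equivalence for $\mathrm{SL}_1(D)$ would give $\theta=0$.
On $X=\Spd\breve F/\varphi^\ZZ$, the line bundle defining $\theta$ is the trivial bundle on $\Spd\breve F$, with descent datum a uniformizer or its inverse.
So $\theta$ is, up to sign, the class of a uniformizer in
\[
H^2(X,\mu_\ell)=H^1(\ZZ,\breve F^\times/\ell)=\ZZ/\ell .
\]
This class is nonzero.
\end{proof}

\end{document}
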